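\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\dist}{{\mathrm{dist}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Localization in quasicrystals]{Localization in perfectly ordered quasicrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a quasicrystal without any disorder can localize all quantum
states. We give explicit aperiodic potentials with finitely many values that
arise both from the golden mean cut and project scheme and from a primitive
substitution. For every element of their hull the Schr\"odinger operator has
pure point spectrum, uniformly localized eigenfunctions and dynamical
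localization. The decay is stretched exponential, with an exponent that can be
made arbitrarily close to one. Such step function potentials exist for a given
frequency if and only if it is badly approximable. As a consequence,
localization occurs on linearly repetitive Delone dynamical systems of finite
type in every dimension, with a continuous integrated density of states.
\end{abstract}

\maketitle

\section*{Introduction}

The spectral theory of solids is usually organized around three classes of
models. Crystals have absolutely continuous spectrum. Strongly disordered media
have pure point spectrum, and their wave packets do not spread. Quasicrystals
are expected to form a third class, with singular continuous spectrum and
states that are neither extended nor localized.

Lenz and Stollmann \cite{ls} set up a framework for this third class in
arbitrary dimension: operators of finite range over Delone dynamical systems of
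finite type. They point out that the strong ergodic properties of the one
dimensional models carry over, while spectral consequences are lacking. The
basic question is which spectral properties are forced by aperiodic order. In
particular, does perfect order prevent localization?

We show that it does not, in any dimension, including dimension one. Let us
describe the simplest example. Take $\alpha=(\sqrt5-1)/2$ and a large integer
$K$. Let $f_K(x)$ be the fractional part of $x$, rounded down to the nearest
number of the form $(a+b\alpha)/K$ with $a,b\in\ZZ$ and $|b|\le K$. Consider
$$
(H\psi)(n)=\psi(n+1)+\psi(n-1)+\lambda f_K(\theta+n\alpha)\psi(n)
$$
on $\ell^2(\ZZ)$. The potential takes finitely many values, it is linearly
repetitive, and it is generated by a primitive substitution on its set of
values. Our main result, Theorem \ref{main}, says the following. Given
$\beta<1$, if $K$ is large, then for every $\lambda\ge6$ and {\it every}
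$\theta$ the operator $H$ has pure point spectrum and
$$
\sup_{t\in\RR}|\langle\delta_m,e^{-itH}\delta_n\rangle|\le Ce^{-|m-n|^\beta}.
$$
Exponential decay is impossible for linearly repetitive potentials. We also
determine the frequencies for which a step function can localize (Corollary
\ref{dicho}), treat weak coupling (Theorem \ref{weak}), and pass to Delone
dynamical systems in $\RR^d$ (Theorem \ref{delone}).

Let us relate this to earlier work. In dimension one, aperiodic ergodic
potentials with finitely many values have no absolutely continuous spectrum
\cite{ko}. If they are linearly repetitive, the spectrum has measure zero and
the Lyapunov exponent vanishes on it \cite{le}; see \cite{bg} for earlier results
on substitutions. The remaining issue is that of eigenvalues. They have been
excluded for all Sturmian potentials \cite{dkl}, and almost surely or
generically for many codings of rotations and many substitutions, by means of
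local repetitions or palindromes \cite{dp,hks}. We refer to the surveys
\cite{da,deg}, and to \cite{dgy} for the Fibonacci case. To our knowledge, not a
single eigenvalue was known for a whole line operator whose potential comes from
a primitive substitution or from a step function over a rotation. Eigenvalues
do occur for certain non-primitive substitutions \cite{eg}, and numerical work
suggests a weak form of localization for the Rudin--Shapiro potential
\cite{djr}.

In higher dimensions, singular continuous spectrum is generic for continuum
Delone Hamiltonians \cite{ls2}. The eigenfunctions known for tight binding
models of quasicrystals come from finitely supported ones, which correspond to
jumps of the integrated density of states \cite{kls}. Our operators have no such
eigenfunctions and no such jumps.

The work closest to ours in method is that of Jitomirskaya and Kachkovskiy
\cite{jk}, who prove localization for monotone quasiperiodic potentials with
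slope bounded below. We take from \cite{jk} the monotone eigenvalue branches,
the eigenvalue count on boxes of continued fraction length, the pigeonhole
argument against double resonances, and the bound $\log(\lambda/2e)$ for the
sawtooth. Some flat pieces can be admitted perturbatively \cite{kkps}. For a
step function, however, the slope vanishes almost everywhere, and in our
examples the Lyapunov exponent vanishes on the whole spectrum.

Two new points deal with this. First, we place the jumps so that changing
$\theta$ by about $1/n$ changes the potential on a set of sites with gaps much
shorter than $n$. Hence the motion of eigenvalues on a box of length $n$ is
bounded below in terms of transfer matrices over a much shorter length. (Moving
eigenvalues by quantitative unique continuation is familiar from random
operators, see e.g.\ \cite{bk}.) Second, we compare determinants with the actual
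growth of transfer matrices on the preceding scale. The growth rate tends to
zero, but it loses at most a tenth of its value when the scale is multiplied by
a large constant. This suffices for localization.

\section{Generalities on staircase potentials}

In this section we introduce the potentials and show that they have the order
properties expected of a quasicrystal.

\medskip

Let $\|x\|_\ZZ$ denote the distance from $x$ to $\ZZ$. Unless stated otherwise,
$\alpha$ is {\it badly approximable}, and $A\ge2$ is fixed with
\begin{equation}\label{ba}
\|n\alpha\|_\ZZ\ge\frac1{A|n|}\qquad(n\in\ZZ,\ n\neq0).
\end{equation}
By a {\it denominator} we mean the denominator $q$ of a continued fraction
convergent $p/q$ of $\alpha$. Thus $|\alpha-p/q|<q^{-2}$, and by \eqref{ba}
consecutive denominators have ratio at most $A$. Comparing $j\alpha$ with $jp/q$
for the largest denominator $q\le n$ gives the following standard fact.

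\begin{itemize}
\item[(D)] If $J$ consists of $n$ consecutive integers, then $\ZZ+J\alpha$ meets
every open interval of length $2A/n$.
\end{itemize}

For $K\in\NN$ put
$$
B_K=[0,1)\cap\Big\{\frac{a+b\alpha}{K}:a,b\in\ZZ,\ |b|\le K\Big\}.
$$
This finite set cuts $[0,1)$ into intervals of the form $[x,x')$, which we call
{\it cells}. By \eqref{ba} and (D), the length of a cell lies between
$1/(2AK^2)$ and $A/K^2$.

\begin{definition}
{\rm (a)} A {\em staircase of order $K$} is a $1$-periodic function
$f:\RR\to[0,1)$ that is constant on each cell and strictly increases from cell
to cell in $[0,1)$. The smallest of these increments is denoted by $w(f)$.

{\rm (b)} The {\em standard staircase} $f_K$ takes on the cell $[x,x')$ the
value $x$.

{\rm (c)} Put $V_\theta(n)=f(\theta+n\alpha)$. The {\em hull} $X(f)$ is the set
of all $V:\ZZ\to\RR$ that agree on each finite interval with some $V_\theta$.
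\end{definition}

The sites at which $V_\theta$ takes a given value form a cut and project set
with an interval as window. The choice of $B_K$ is explained by the next lemma.

\begin{lemma}\label{jumps}
Let $J$ consist of $L$ consecutive integers and let $U$ be an open interval of
length at least $2A/(K^2L)$. Then there are $\theta\in U$ and $j\in J$ such that
both $\theta+(j-1)\alpha$ and $\theta+j\alpha$ belong to $B_K+\ZZ$.
\end{lemma}

\begin{proof}
The numbers $b-Kj$ with $0\le b<K$ and $j\in J$ are $KL$ consecutive integers.
By (D), applied to $KU$, there is $\theta\in U$ with $K\theta=a+(b-Kj)\alpha$ for
some such $b,j$ and some $a\in\ZZ$. Then $\theta+j\alpha=(a+b\alpha)/K$ and
$\theta+(j-1)\alpha=(a+(b-K)\alpha)/K$.
\end{proof}

A subshift is {\it linearly repetitive} if there is $C$ such that each of its
words of length $n$ occurs in each of its words of length $Cn$. This implies
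minimality and unique ergodicity, see \cite{lp}.

\begin{prop}\label{lr}
For every staircase $f$, the hull $X(f)$ is linearly repetitive and contains no
periodic sequence. It has at most $n\,\#B_K$ words of length $n$.
\end{prop}

\begin{proof}
The word $V_\theta(0)\ldots V_\theta(n-1)$ is constant on the half open arcs
into which the points of $B_K-j\alpha$, $0\le j<n$, cut $\RR/\ZZ$. There are at
most $n\,\#B_K$ arcs. By \eqref{ba}, each has length at least $1/(AK^2(n+1))$.
By (D), every orbit visits each of them with gaps $O(n)$. Finally, $V_\theta$
has no period $m$, since $\theta+m\alpha\ZZ$ meets every cell modulo one. By
minimality the same holds for all $V\in X(f)$.
\end{proof}

A substitution is {\it primitive} if some power of it maps every letter to a
word containing all letters.

\begin{prop}\label{subst}
Let $\alpha=(\sqrt5-1)/2$. For every staircase $f$, the hull $X(f)$ is the
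subshift of a primitive substitution on the set of values of $f$.
\end{prop}

\begin{proof}
Let $S$ be the rotation by $\alpha$ on $[0,1)$. Put $r(x)=2$ for $x<\alpha^2$ and
$r(x)=3$ otherwise. From $\alpha^2=1-\alpha$ one obtains
\begin{equation}\label{renorm}
S^{r(x)}(\alpha^2x)=\alpha^2S(x).
\end{equation}
Let $W(x)$ be the word formed by the values $f(\alpha^2x+j\alpha)$,
$0\le j<r(x)$. We claim that $W$ is constant on cells.

The function $W$ is right continuous. It can jump only at $\alpha^2\in B_K$, or
at a point $x$ with $\alpha^2x+j\alpha\in B_K+\ZZ$ for some $0\le j<r(x)$. In the
latter case $x=m+n\alpha$ with $m,n\in\frac1K\ZZ$, because $\alpha$ is a unit of
$\ZZ[\alpha]$. The coefficient of $\alpha$ in $\alpha^2x+j\alpha$ is
$$
2n-m+j=(2+\alpha)n-(x-j),
$$
and it lies in $[-1,1]$. Since $j=2$ requires $x\ge\alpha^2$, we have
$-1-\alpha\le x-j<1$. Hence $|n|\le1$ and $x\in B_K$, which proves the claim.

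Thus $\sigma(f(x))=W(x)$ defines a substitution. By \eqref{renorm}, it maps
$(V_x(n))_{n\ge0}$ to $(V_{\alpha^2x}(n))_{n\ge0}$. So the image of any letter
under $\sigma^k$ is a word of $X(f)$ of length at least $2^k$. By Proposition
\ref{lr}, it contains any given word of $X(f)$ once $k$ is large. Therefore
$\sigma$ is primitive and generates $X(f)$.
\end{proof}

\section{Finite boxes and the density of states}

In this section we study how the eigenvalues on a finite box depend on the
phase. The outcome is a lower bound on determinants that holds outside a
controlled number of short arcs.

\medskip

Fix a staircase $f$ of order $K$ and $\lambda>0$. For $V\in X(f)$ define
$$
(H_V\psi)(n)=\psi(n+1)+\psi(n-1)+\lambda V(n)\psi(n).
$$
Let $H_n(\theta)$ be the restriction of $H_{V_\theta}$ to $\{0,\ldots,n-1\}$. Its
eigenvalues are simple. We denote them by $E_1(\theta)<\dots<E_n(\theta)$, and we
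put $E_m=-\infty$ for $m\le0$ and $E_m=+\infty$ for $m>n$. Let $N_n(\theta,x)$ be
the number of eigenvalues not exceeding $x$. Then $N_n(\theta,x)/n$ converges to
the integrated density of states $N(x)$, which is continuous \cite{cl,ds}.

All these spectra lie in $[-2,\lambda+2]$. We fix an energy $E$ in this interval
and put $\Lambda=\lambda+4$. Note that $\log\Lambda>1$. Set
$$
P_n(\theta)=\det(E-H_n(\theta)),\qquad
M_n(\theta)=\prod_{j=n-1}^{0}\begin{pmatrix}E-\lambda V_\theta(j)&-1\\1&0\end{pmatrix}.
$$
Up to sign, the entries of $M_n(\theta)$ are $P_n(\theta)$ and the three
determinants obtained by deleting one or both end points of the box. The growth
of transfer matrices is measured by
$$
\gamma(n)=\max_\theta\log\|M_n(\theta)\|,\qquad
\Gamma(n)=\max_{0\le m\le n}\gamma(m).
$$
Submultiplicativity gives, for all $n,q\in\NN$,
\begin{equation}\label{sub}
0\le\gamma(n)\le\Gamma(n)\le n\log\Lambda,\qquad
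\Gamma(n)\le\frac nq\gamma(q)+\Gamma(q).
\end{equation}

The next two lemmas are variants of observations in \cite{jk}. They only use
that $f$ is periodic and nondecreasing on $[0,1)$.

\begin{lemma}\label{branch}
Let $s(\theta)=\sum_{j=0}^{n-1}\lfloor\theta+j\alpha\rfloor$. For $i\in\ZZ$, the
function $\mu_i(\theta)=E_{i+s(\theta)}(\theta)$ is nondecreasing on $\RR$, and
$\mu_i(\theta+1)=\mu_{i+n}(\theta)$.
\end{lemma}

\begin{proof}
Increase the arguments $\theta+j\alpha$ of $f$ one at a time. If the integer part
does not change, no eigenvalue decreases. If it does change, the index grows by
at least one, while the matrix changes by rank at most one, and interlacing
applies. The last claim follows from $s(\theta+1)=s(\theta)+n$.
\end{proof}

\begin{lemma}\label{count}
If $q\ge3$ is a denominator, then $|N_q(\theta,x)-qN(x)|\le9$ for all $\theta$
and $x$.
\end{lemma}

\begin{proof}
Consider a function $F:\RR^q\to\ZZ$ with the following three properties. It is
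nondecreasing in each variable, it is invariant under cyclic permutations, and it
increases by one if one is added to a variable. Let $p/q$ be the convergent and
put $g(\theta)=F((\theta+jp/q)_{0\le j<q})$. Then $g(\theta+p/q)=g(\theta)+p$ and
$g(\theta+1)=g(\theta)+q$. Hence $g(\theta+1/q)=g(\theta)+1$. As $g$ is monotone,
the oscillation of $g(\theta)-q\theta$ over $\RR$ is at most $1$. Since
$|j\alpha-jp/q|\le1/q$, the oscillation of $F((\theta+j\alpha)_j)-q\theta$ is at
most $3$.

For $y\in\RR^q$ let $\nu(y)$ be the number of eigenvalues not exceeding $x$ of
the Schr\"odinger operator on $\ZZ/q\ZZ$ with potential $\lambda f(y_j)$. The
functions $\sum_j\lfloor y_j\rfloor$ and $\sum_j\lfloor y_j\rfloor-\nu(y)$ both
have the three properties; monotonicity is seen as in Lemma \ref{branch}. So the
oscillation of $\nu((\theta+j\alpha)_j)$ is at most $6$.

Removing a bond is a perturbation with one positive and one negative eigenvalue,
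so it changes the count by at most one. Thus the oscillation of $N_q(\cdot,x)$ is
at most $8$. Cutting a box of length $mq$ into $m$ pieces now gives
$|N_{mq}(\theta',x)-mN_q(\theta,x)|\le9m$ for all $\theta,\theta'$. Divide by $m$
and let $m\to\infty$.
\end{proof}

As a consequence, every nonresonant box realizes almost the maximal growth rate
of any shorter scale.

\begin{prop}\label{det}
Let $3\le q\le n$ be denominators and let $0<\delta\le1$. If
$\dist(E,\sigma(H_n(\theta)))\ge\delta$, then
$$
\frac1n\log|P_n(\theta)|\ge\frac{\gamma(q)}q-\frac{45}q\log\frac\Lambda\delta .
$$
\end{prop}

\begin{proof}
For $x\in[-2,\lambda+2]$ put
$$
h(x)=\log\max(|x-E|,\delta)=\log\Lambda-\int_\delta^\Lambda\chi_{[E-r,E+r]}(x)\,\frac{dr}r,
$$
and let $u=\int h\,dN$. Let $H'$ be some $H_q(\theta')$, possibly with one or
both end points deleted. By Lemma \ref{count} and interlacing, the number of
eigenvalues of $H'$ in any interval differs by at most $22$ from $q$ times the
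$dN$-measure of that interval. The integral formula for $h$ gives
$$
\log|\det(E-H')|\le\mathrm{tr}\,h(H')\le qu+22\log(\Lambda/\delta).
$$
The norm of a $2\times2$ matrix is at most twice the largest modulus of an
entry. Hence $\gamma(q)\le qu+23\log(\Lambda/\delta)$. In the same way, the
assumption on $\theta$ gives
$$
\log|P_n(\theta)|=\mathrm{tr}\,h(H_n(\theta))\ge nu-22\log(\Lambda/\delta).
$$
The claim follows by eliminating $u$.
\end{proof}

We turn to the resonant phases. The following estimate replaces the lower bound
on the slope of $f$. What matters is that $\delta$ involves $\Gamma(L)$, and
that $L$ may be much smaller than $n$ when $K$ is large.

\begin{prop}\label{wegner}
Assume $\lambda w(f)\ge K^{-3}$. Let $1\le L<n$ be integers, and let
$$
\frac{6A}{K^2L}\le\ell\le\frac1{An},\qquad
\delta=\frac{e^{-2\Gamma(L)}}{10\,n^2K^3\Lambda}.
$$
Then $\{\theta\in\RR/\ZZ:\dist(E,\sigma(H_n(\theta)))<\delta\}$ is a union of at
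most $n$ arcs, each of length less than $\ell$.
\end{prop}

\begin{proof}
By Lemma \ref{branch}, the sets $U_i=\{\theta\in\RR:|\mu_i(\theta)-E|<\delta\}$
are intervals, and $U_{i+n}=U_i-1$. So the set in question is the image of
$U_1\cup\dots\cup U_n$. Suppose that some $U_i$ has length at least $\ell$.

By \eqref{ba}, the points of $\ZZ-j\alpha$, $0\le j<n$, are more than $\ell$
apart. Hence $U_i$ contains an interval $[\theta,\theta']$ of length $\ell/3$
that avoids them. On this interval $s$ is constant, so $\mu_i=E_m$ with a fixed
$m$. Moreover, the diagonal matrix $W=H_n(\theta')-H_n(\theta)$ satisfies
$0\le W\le\Lambda$. By Lemma \ref{jumps}, any $L$ consecutive integers in
$[1,n-1]$ include a $j$ with
\begin{equation}\label{two}
W(j-1)\ge K^{-3},\qquad W(j)\ge K^{-3}.
\end{equation}

Let $e(t)$ be the $m$-th eigenvalue of $H_n(\theta)+tW$ for $0\le t\le1$. It is
smooth and nondecreasing, and it stays within $\delta$ of $E$. By the mean value
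theorem there are $t$ and a normalized eigenvector $\psi$ for $e(t)$ with
$$
\langle\psi,W\psi\rangle=e'(t)\le2\delta.
$$
Therefore $\varphi=(H_n(\theta)-E)\psi=(e(t)-E-tW)\psi$ satisfies
$$
\|\varphi\|\le\delta+\sqrt{2\Lambda\delta}\le2\sqrt{\Lambda\delta}.
$$

Choose $k$ with $|\psi(k)|\ge n^{-1/2}$, and then $j$ as in \eqref{two} with
$|j-k|\le L$. Put $\psi(-1)=0$ and $\Psi(l)=(\psi(l),\psi(l-1))$. Then
$\|\Psi(j)\|^2\le2K^3\delta$. We solve $(H_n(\theta)-E)\psi=\varphi$ from $j$ to
$k$ by variation of constants. This involves at most $L$ entries of $\varphi$,
and transfer matrices over at most $L$ sites or their inverses. All these
matrices have norm at most $e^{\Gamma(L)}$. Hence
$$
n^{-1/2}\le\|\Psi(k)\|\le e^{\Gamma(L)}\big(\|\Psi(j)\|+\sqrt L\,\|\varphi\|\big)
\le3e^{\Gamma(L)}\sqrt{nK^3\Lambda\delta}.
$$
This contradicts the definition of $\delta$.
\end{proof}

\section{A criterion for localization}

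In this section we show that growth of transfer matrices over the single length
$K$ implies localization.

\begin{definition}
An energy $E$ is {\em $(\beta,C)$-localized} if the following holds. For every
$V\in X(f)$ and every polynomially bounded solution $\psi$ of $H_V\psi=E\psi$
there is $x\in\ZZ$, called a {\em center} of $\psi$, with
$$
|\psi(y)|\le Ce^{-2|y-x|^\beta}|\psi(x)|\qquad(y\in\ZZ).
$$
\end{definition}

\begin{theorem}\label{crit}
Let $\beta,\kappa\in(0,1)$. There is $K_0=K_0(A,\beta,\kappa)$, and for each
$K\ge K_0$ there is $C=C(A,\beta,\kappa,K)$, with the following property. Let $f$
be a staircase of order $K$, let $\lambda>0$ and $E\in[-2,\lambda+2]$, and assume
$$
\lambda w(f)\ge K^{-3},\qquad\gamma(K)\ge\kappa K\log\Lambda .
$$
Then $E$ is $(\beta,C)$-localized.
\end{theorem}

\begin{proof}
{\it Step 1: Choice of scales.} Put $\beta'=(1+\beta)/2$ and $D=2/\kappa$. Fix
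$R\ge3600D$ with $R^{1-\beta'}\ge10/9$. Take $K_0$ so large that every $K\ge K_0$
satisfies
\begin{gather}
K^2\ge12A^2(AR)^3,\qquad A^2R\sqrt K\le\kappa K/2,\label{K1}\\
900D\big(2+\log(10A^2R^2t^8)\big)\le t^{\beta'}\quad\mbox{for all }t\ge\sqrt K.\label{K2}
\end{gather}
Let $Q_0$ be the least denominator that is at least $\sqrt K$, and $Q_{k+1}$ the
least denominator that is at least $RQ_k$. Then
\begin{equation}\label{scales}
Q_0\le A\sqrt K,\qquad R\le Q_{k+1}/Q_k\le AR,\qquad(9/10)^kQ_k\ge Q_k^{\beta'},
\end{equation}
where the last inequality uses $Q_k\ge R^k$. Write $g_k=\gamma(Q_k)/Q_k$ and
$G_k=\Gamma(Q_k)/Q_k$.

\medskip

{\it Step 2: The induction.} We prove the following two statements for all
$k\ge1$.

\begin{itemize}
\item[(A$_k$)] $g_k\ge(9/10)^kD^{-1}\log\Lambda$, \ $G_k\le Dg_k$ \ and \
$G_{k-1}\le2Dg_k$.
\item[(B$_k$)] We have $\log|P_{Q_{k+1}}(\theta)|\ge\frac9{10}Q_{k+1}g_k$ for all
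$\theta$ outside a union of at most $Q_{k+1}$ arcs, each of length less than
$1/(2AQ_{k+2})$.
\end{itemize}

By the assumption and \eqref{sub} we have
$\kappa K\log\Lambda\le Kg_1+Q_1\log\Lambda$. By \eqref{K1} and \eqref{scales} we
have $Q_1\le\kappa K/2$. Hence $g_1\ge D^{-1}\log\Lambda$. As
$G_0,G_1\le\log\Lambda$, this proves (A$_1$).

Assume (A$_k$). We apply Proposition \ref{wegner} with
$$
n=Q_{k+1},\qquad L=Q_{k-1},\qquad\ell=\frac1{2AQ_{k+2}},
$$
which is allowed by \eqref{K1} and \eqref{scales}. The resulting $\delta$
satisfies
$$
\log(\Lambda/\delta)=2Q_{k-1}G_{k-1}+\log(10\,Q_{k+1}^2K^3\Lambda^2).
$$
The first term is at most $4DQ_kg_k/R\le Q_kg_k/900$. Since $K\le Q_k^2$, the
second term is at most
$$
\big(2+\log(10A^2R^2Q_k^8)\big)\log\Lambda\le\frac{Q_k^{\beta'}\log\Lambda}{900D}
\le\frac{Q_kg_k}{900},
$$
by \eqref{K2}, \eqref{scales} and (A$_k$). Thus
$45\log(\Lambda/\delta)\le Q_kg_k/10$. Now Proposition \ref{det} with $q=Q_k$
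gives (B$_k$).

The arcs in (B$_k$) have total length less than one. Hence
$g_{k+1}\ge\frac9{10}g_k$. This yields the first and the third inequality in
(A$_{k+1}$). The second one follows from \eqref{sub}:
$$
G_{k+1}\le g_k+G_k/R\le(1+D/R)g_k\le2g_{k+1}\le Dg_{k+1}.
$$

\medskip

{\it Step 3: No solution is large at two distant sites.} Let $V\in X(f)$ and
$H_V\psi=E\psi$. Put $c=1/(10DAR)$. We claim that
\begin{equation}\label{min}
\min(|\psi(x)|,|\psi(y)|)\le2e^{-cm^{\beta'}}\max_{|z-x|\le2m}|\psi(z)|
\end{equation}
whenever $m=|x-y|\ge Q_2$. Only finitely many sites are involved, so we may
assume that $V=V_\theta$ on them. Choose $k\ge1$ with $Q_{k+1}\le m\le Q_{k+2}$
and put $n=Q_{k+1}$.

Call a box $I=\{a,\ldots,a+n-1\}$ {\it admissible} for $z$ if both of its end
points are within $3n/4$ of $z$. The number of boxes admissible for $z$ is
$2\lfloor3n/4\rfloor-n+2>n/2$, and they all contain $z$. As $m\ge n$, more than
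$n$ different boxes are admissible for $x$ or for $y$. Their left end points $a$
differ by at most $2Q_{k+2}$. By \eqref{ba}, each arc in (B$_k$) therefore
contains at most one of the phases $\theta+a\alpha$. Hence there are
$z\in\{x,y\}$ and a box $I$ admissible for $z$ with
$$
\log|P_n(\theta+a\alpha)|\ge\tfrac9{10}ng_k .
$$

By Cramer's rule, the Green function of $I$ between $z$ and an end point is, up
to sign, a determinant over at most $3n/4$ consecutive sites divided by
$P_n(\theta+a\alpha)$. By \eqref{sub} and (A$_k$),
$$
\Gamma(\lfloor3n/4\rfloor)\le\tfrac34ng_k+Q_kG_k\le\big(\tfrac34+\tfrac DR\big)ng_k
\le\tfrac45ng_k .
$$
Expressing $\psi(z)$ through the boundary values of $\psi$, we obtain
$$
|\psi(z)|\le e^{-ng_k/10}\big(|\psi(a-1)|+|\psi(a+n)|\big).
$$
Finally, $ng_k\ge n^{\beta'}/D\ge m^{\beta'}/(DAR)$ by (A$_k$) and
\eqref{scales}. This proves \eqref{min}.

\medskip

{\it Step 4: Conclusion.} Let $\psi\ne0$ be polynomially bounded, and fix $x$
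with $\psi(x)\neq0$. The right hand side of \eqref{min} decays faster than any
power of $m$. So for large $m$ the minimum equals $|\psi(y)|$, and
$\psi\in\ell^2(\ZZ)$. Now let $x$ be a point where $|\psi|$ is maximal. Then
\eqref{min} gives
$$
|\psi(y)|\le2e^{-c|y-x|^{\beta'}}|\psi(x)|\qquad\mbox{for }|y-x|\ge Q_2 .
$$
Since $\beta'>\beta$ and $Q_2\le A^3R^2\sqrt K$, the theorem follows.
\end{proof}

The passage to spectral statements is standard.

\begin{lemma}\label{spec}
Let $S$ be a Borel set of $(\beta,C)$-localized energies and let $V\in X(f)$.
Then $H_V$ has pure point spectrum in $S$, and
$$
\sup_{t\in\RR}|\langle\delta_m,e^{-itH_V}\chi_S(H_V)\delta_n\rangle|
\le C'e^{-|m-n|^\beta},
$$
where $C'$ depends only on $\beta$ and $C$.
\end{lemma}

\begin{proof}
Spectrally almost every energy admits a nonzero polynomially bounded solution
\cite{cl}. In $S$ all such energies are eigenvalues, which proves the first
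claim. A normalized eigenfunction with center $x$ has $|\psi(x)|^2\ge c_0$ for
some $c_0=c_0(\beta,C)>0$. By Bessel's inequality, at most $1/c_0$ members of an
orthonormal basis of eigenfunctions have center $x$. So the left hand side is at
most
$$
\frac{C^2}{c_0}\sum_{x\in\ZZ}e^{-2|m-x|^\beta-2|n-x|^\beta}
\le\frac{C^2}{c_0}\,e^{-|m-n|^\beta}\sum_{x\in\ZZ}e^{-|x|^\beta}.
$$
\end{proof}

\section{Schr\"odinger operators in dimension one}

In this section we verify the criterion and obtain our main result.

\medskip

We compare the standard staircase with the sawtooth
$\tilde f(x)=x-\lfloor x\rfloor$. Objects belonging to the sawtooth carry a
tilde. Let $\tilde\rho_n$ be the normalized eigenvalue counting measure of
$\tilde H_n(\theta)$, averaged over $\theta\in[0,1)$, and put
$$
\tilde L_n(E)=\int\log|E-x|\,d\tilde\rho_n(x)
=\frac1n\int_0^1\log|\tilde P_n(\theta)|\,d\theta .
$$

\begin{lemma}\label{saw}
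{\rm (a)} The measure $\tilde\rho_n$ has a density bounded by $1/\lambda$, and
$\tilde L_n\ge\log(\lambda/2e)$.

{\rm (b)} For $f=f_K$ and every $E\in[-2,\lambda+2]$,
$$
\gamma(K)/K\ge\tilde L_K(E)-5AK^{-1/2}\log\Lambda .
$$
\end{lemma}

\begin{proof}
(a) The branches $\tilde\mu_i$ of Lemma \ref{branch} are nondecreasing. Where they
are finite, they have slope $\lambda$ between their jumps. Hence
$n\tilde\rho_n(J)=\sum_{i=1}^n|\tilde\mu_i^{-1}(J)|\le n|J|/\lambda$ for every
interval $J$. Among probability measures with this bound, the integral of
$\log|E-x|$ is smallest for the uniform measure on
$[E-\lambda/2,E+\lambda/2]$. There it equals $\log(\lambda/2e)$.

(b) Since $|f_K-\tilde f|\le A/K^2$, corresponding eigenvalues of $H_K(\theta)$
and $\tilde H_K(\theta)$ differ by at most $\lambda A/K^2$. Let $\Theta$ be the
set of $\theta\in[0,1)$ with
$\dist(E,\sigma(\tilde H_K(\theta)))\ge2\lambda AK^{-3/2}$. For $\theta\in\Theta$,
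comparing the determinants factor by factor gives
$$
\log|\tilde P_K(\theta)|\le\log|P_K(\theta)|-K\log\big(1-\tfrac12K^{-1/2}\big)
\le\gamma(K)+\sqrt K .
$$
By (a), the complement of $\Theta$ has measure at most $4AK^{-1/2}$. On it we use
$\log|\tilde P_K|\le K\log\Lambda$. Integration over $\theta$ gives the claim.
\end{proof}

\begin{theorem}\label{main}
Let $\alpha$ be badly approximable and let $0<\beta<1$. For every sufficiently
large $K$ there is a constant $C$ such that the following holds for all
$\lambda\ge6$ and all $V\in X(f_K)$.

{\rm (a)} The operator $H_V$ has an orthonormal basis of eigenfunctions. For each
of them there is $x\in\ZZ$ with $|\psi(n)|\le Ce^{-|n-x|^\beta}$ for all $n$.

{\rm (b)} For all $m,n\in\ZZ$ we have
$\sup_{t\in\RR}|\langle\delta_m,e^{-itH_V}\delta_n\rangle|\le Ce^{-|m-n|^\beta}$.

\noindent The same conclusions hold for every staircase $f$ of order $K$, all
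$V\in X(f)$ and all $\lambda\ge\lambda_0(f)$.
\end{theorem}

\begin{proof}
By Lemma \ref{spec} it suffices to check the assumptions of Theorem \ref{crit}
with $\kappa=1/50$ for all $E\in[-2,\lambda+2]$.

Let $f=f_K$ and $\lambda\ge6$. Then $\lambda w(f)\ge3/(AK^2)\ge K^{-3}$ once
$K\ge A$. The ratio $\log(\lambda/2e)/\log(\lambda+4)$ increases with $\lambda$
and exceeds $1/25$ at $\lambda=6$. So Lemma \ref{saw} gives
$\gamma(K)\ge\kappa K\log\Lambda$ as soon as $5AK^{-1/2}\le1/50$.

Let $f$ be any staircase of order $K>A$. At most one cell satisfies
$|\lambda f-E|<\lambda w(f)/2$. The phases $\theta$ for which some
$\theta+j\alpha$, $0\le j<K$, lies in this cell modulo one have measure at most
$A/K<1$. For any other phase, all eigenvalues of $H_K(\theta)$ are at distance at
least $\lambda w(f)/2-2$ from $E$. For large $\lambda$ this distance exceeds
$\Lambda^\kappa$, and both assumptions hold.
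\end{proof}

Together with Propositions \ref{lr} and \ref{subst}, this gives the following.

\begin{coro}
There is an aperiodic primitive substitution on a finite set of real numbers
such that the Schr\"odinger operator has pure point spectrum and dynamical
localization for every potential in its subshift.
\end{coro}

\begin{remark}{\rm The value $\beta=1$ cannot be reached. For a linearly
repetitive subshift one has $\gamma(n)=o(n)$ at every energy in the spectrum
\cite{le}. Hence no eigenfunction decays exponentially.}
\end{remark}

The assumption on the frequency is sharp as well. By a step function we mean a
$1$-periodic real function that is constant on each of finitely many intervals
partitioning $[0,1)$.

\begin{coro}\label{dicho}
For an irrational number $\alpha$ the following are equivalent:
\begin{itemize}
\item[{\rm (i)}] $\alpha$ is badly approximable.
\item[{\rm (ii)}] For some step function $v$, the Schr\"odinger operator with
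potential $v(\theta+n\alpha)$ has pure point spectrum for every $\theta$.
\item[{\rm (iii)}] For some step function $v$, this operator has an eigenvalue
for a set of $\theta$ of positive measure.
\end{itemize}
\end{coro}

\begin{proof}
Theorem \ref{main} shows that (i) implies (ii), and (ii) clearly implies (iii).
The remaining implication is the argument of \cite{dp}. If (i) fails, then
$q\|q\alpha\|_\ZZ\to0$ along a sequence of integers $q\to\infty$. Let $v$ have $r$
discontinuities modulo one. Outside a set of phases of measure at most
$2rq\|q\alpha\|_\ZZ$, the potential takes the same value at $n$ and $n+q$ for all
$-q\le n<q$. So for almost every $\theta$ this happens for infinitely many $q$.
By Gordon's three block lemma \cite{dp,da}, such a potential admits no
eigenvalue.
\end{proof}

Localization of most states does not require strong coupling.

\begin{theorem}\label{weak}
Let $\alpha$ be badly approximable, let $\lambda>0$ be arbitrary, and let
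$\beta,\varepsilon\in(0,1)$. There is an open set $S\subset\RR$ such that, for all
large $K$ and $f=f_K$, we have $\int_SdN>1-\varepsilon$ and all energies in $S$
are $(\beta,C)$-localized with a common $C$. In particular, the conclusions of
Lemma \ref{spec} hold for every $V\in X(f_K)$.
\end{theorem}

\begin{proof}
The measures $\tilde\rho_n$ converge weakly to the density of states measure
$\tilde\rho$ of the sawtooth. By Lemma \ref{saw}(a), $\tilde\rho$ is absolutely
continuous, and $\tilde L_n$ converges locally uniformly to the continuous
function $\tilde L(E)=\int\log|E-x|\,d\tilde\rho(x)$. By the Thouless formula
\cite{cl}, $\tilde L$ is the Lyapunov exponent of the sawtooth.

Damanik and Killip \cite{dk} showed that the Lyapunov exponent is positive
Lebesgue almost everywhere for a sampling function over an irrational rotation
that is continuous except for one jump. Hence there is $\kappa\in(0,1)$ such that
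$$
S=\{E\in(-2,\lambda+2):\tilde L(E)>2\kappa\log\Lambda\}
$$
satisfies $\tilde\rho(S)>1-\varepsilon$. As $f_K\to\tilde f$ uniformly, the
measures $dN$ converge weakly to $\tilde\rho$. So $\int_SdN>1-\varepsilon$ for
large $K$. For large $K$ we also have $\lambda w(f_K)\ge K^{-3}$, and
$\gamma(K)\ge\kappa K\log\Lambda$ on $S$ by Lemma \ref{saw}(b). Now apply Theorem
\ref{crit}.
\end{proof}

\section{Tight binding operators on Delone sets}

In this section we return to the setting of \cite{ls}.

\medskip

A {\it Delone dynamical system of finite type} is a closed, translation
invariant set $\Omega$ of Delone sets in $\RR^d$ that has, up to translation,
finitely many patches of each radius. It is {\it linearly repetitive} if there is
$C$ such that each patch of radius $s\ge1$ occurs in every ball of radius $Cs$. A
family $(H_\omega)_{\omega\in\Omega}$ of operators on $\ell^2(\omega)$ has {\it
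finite range} if, for some $s$, the matrix element between $x$ and $y$ vanishes
for $|x-y|\ge s$ and otherwise depends only on $y-x$ and the patch of radius $s$
around $x$.

\begin{theorem}\label{delone}
Let $d\ge1$ and $0<\beta<1$. There are an aperiodic, linearly repetitive Delone
dynamical system $\Omega$ of finite type in $\RR^d$ and a selfadjoint family
$(H_\omega)$ of finite range with the following properties.

{\rm (a)} Each $H_\omega$ is the adjacency operator of a graph isomorphic to
$\ZZ^d$ plus a potential. It has no finitely supported eigenfunction, and the
integrated density of states is continuous.

{\rm (b)} For every $\omega\in\Omega$ the operator $H_\omega$ has pure point
spectrum, and
$$
\sup_{t\in\RR}|\langle\delta_x,e^{-itH_\omega}\delta_y\rangle|\le Ce^{-|x-y|^\beta}
\qquad(x,y\in\omega)
$$
with $C$ independent of $\omega$.

{\rm (c)} The spectrum is a Cantor set of box counting dimension zero.
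\end{theorem}

\begin{proof}
Take $\alpha,K,\lambda$ as in Theorem \ref{main}. Let $\Omega$ consist of all
translates of the sets
$$
\omega=\big\{n+\tfrac14(V^1(n_1),\ldots,V^d(n_d)):n\in\ZZ^d\big\},
\qquad V^1,\ldots,V^d\in X(f_K).
$$
Identify $\omega$ with $\ZZ^d$. Let $H_\omega$ be the adjacency operator of
$\ZZ^d$ plus the potential $\lambda\sum_iV^i(n_i)$.

The set $\Omega$ is a continuous image of $X(f_K)^d\times[0,1]^d$, hence closed,
and it is of finite type. The difference of two points of $\omega$ determines,
by rounding, the difference $n-m$ of their labels. It therefore determines the
numbers $V^i(n_i)-V^i(m_i)$ as well. The least value $0$ occurs in each $V^i$ with
bounded gaps. So a patch of fixed radius determines the values $V^i(n_i)$ at its
center. This shows that $(H_\omega)$ has finite range. Aperiodicity and linear
repetitivity now follow from Proposition \ref{lr}.

(a) Suppose $\psi$ is a finitely supported eigenfunction. Take $n$ in its support
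with maximal first coordinate. The eigenvalue equation at $n+(1,0,\ldots,0)$ gives
$\psi(n)=0$, a contradiction. The integrated density of states of an ergodic
Schr\"odinger operator on $\ZZ^d$ is continuous by \cite{ds}.

(b) Tensor products of eigenfunctions of the $H_{V^i}$ form a basis of
eigenfunctions, and $e^{-itH_\omega}$ is the tensor product of the
$e^{-itH_{V^i}}$. The bound follows from Theorem \ref{main}, since
$\sum_i|m_i-n_i|^\beta\ge|m-n|^\beta$ and the displacements are bounded.

(c) Cut off an eigenfunction of $H_{V^i}$ at distance $L$ from its center. This
shows that its eigenvalue is within $O(e^{-L^\beta})$ of an eigenvalue of a box of
length $2L+1$. By Proposition \ref{lr} these boxes have $O(L^2)$ eigenvalues
altogether. So for every $L$ the spectrum of $H_\omega$ is covered by $O(L^{2d})$
closed intervals of length $O(e^{-L^\beta})$, and its box counting dimension is
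zero. By minimality the spectrum is the support of the density of states
measure. By (a) it has no isolated points.
\end{proof}

\begin{remark}{\rm For $d\ge2$ these operators are separable, and all our
examples use a large number of potential values. The arguments do not determine
the spectral type of the Rudin--Shapiro Hamiltonian or of the Laplacian on the
Penrose tiling. They show that continuous spectrum for such models cannot follow
from finite type, linear repetitivity, a substitution rule or a cut and project
description alone.}
\end{remark}

\end{document}
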